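\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Comm}{\operatorname{Comm}}

\begin{document}
\title[Virtual poly-freeness of $\cA_{H_3}$ and of arithmetic lattices]
{The Artin group of type $H_3$ and large cocompact arithmetic hyperbolic lattices are virtually poly-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bestvina asked whether Artin groups are virtually poly-free. We show that the answer is yes for the exceptional finite type $H_3$. The main step concerns a cocompact arithmetic lattice in $SO_0(n,1)$ or $PU(n,1)$ which virtually surjects onto a non-abelian free group. We prove that such a lattice has a finite index subgroup which maps to a finite product of free groups with free kernel. It follows that a cocompact arithmetic lattice in $PU(n,1)$ is virtually poly-free if and only if it is large.
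\end{abstract}

\maketitle

\section{Introduction}

A Coxeter matrix $(m_{st})$, indexed by a finite set, determines an {\it Artin group}. It has one generator for each index, and one relation $sts\cdots=tst\cdots$, with $m_{st}$ letters on each side, for each pair $s\neq t$ with $m_{st}<\infty$. Adding the relations $s^2=1$ gives the {\it Coxeter group}. The Artin group is of {\it finite type} when the Coxeter group is finite. The irreducible finite types are
$$A_n,\ B_n,\ D_n,\ F_4,\ I_2(m),\qquad H_3,\ H_4,\ E_6,\ E_7,\ E_8.$$
The Coxeter group of type $H_3$ is the symmetry group of the icosahedron, and its Artin group is
$$\cA_{H_3}=\langle a,b,c\ |\ ababa=babab,\ bcb=cbc,\ ac=ca\rangle .$$

By a {\it poly-free} group we mean a group with a finite subnormal series whose factors are free, of any rank. It is {\it normally poly-free} if the terms of the series can be taken normal in the whole group. A group has a property {\it virtually} if some finite index subgroup has it. A group is {\it large} if it virtually surjects onto a non-abelian free group.

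Bestvina [\cite{Bes}, Question 2] asked whether Artin groups, and in particular those of finite type, are virtually poly-free. Positive answers are known for several families of infinite type. They include the right-angled Artin groups \cite{HS} and the even Artin groups of type FC \cite{BMP}. Li and Roushon \cite{LR} settled the affine type $\widetilde B_n$ by fibering an arrangement complement by punctured curves. The finite types listed as known in \cite{Rou} are the first five above, and they are all credited to fibrations of Brieskorn \cite{Br}. We know of no answer in the literature for any of the last five.

Here we treat the first of those five types. This completes the answer for Artin groups of finite type and rank at most three.

\begin{thm}\label{mt}
$\cA_{H_3}$ is virtually normally poly-free.
\end{thm}

The proof does not construct a fiber bundle. It passes through a cocompact complex hyperbolic lattice, and rests on the following general result.

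\begin{thm}\label{lattice}
Let $\Gamma$ be a cocompact arithmetic lattice in $SO_0(n,1)$ or in $PU(n,1)$, $n\geq 2$. If $\Gamma$ is large, then it is virtually normally poly-free. Conversely, a virtually poly-free cocompact lattice in $PU(n,1)$ is large.
\end{thm}

Many real hyperbolic lattices were already known to be virtually poly-free, since they virtually embed in right-angled Artin groups; see for instance \cite{BHW}. No such embedding exists for a cocompact lattice in $PU(n,1)$, $n\geq 2$ (\cite{Py}). As far as we know, none of these lattices had been shown to be virtually poly-free. The nearest result is that of Agol and Stover \cite{AS}, who found cocompact lattices in $PU(2,1)$ which are virtually RFRS, and hence virtually locally indicable. Large examples in $PU(2,1)$ go back to Livn\'e; see \cite{Der}.

\begin{proof}[Proof of Theorem \ref{lattice}]
Suppose that $\Gamma$ is large. By Proposition \ref{kernel}, a finite index subgroup $\Gamma_0$ has a homomorphism with free kernel to a product $F^k$ of free groups. The preimages of $1\subset F\subset F^2\subset\cdots\subset F^k$ are normal in $\Gamma_0$. The first one is free, and the successive quotients embed in $F$. So $\Gamma_0$ is normally poly-free.

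For the converse, let $\Pi$ be a poly-free cocompact lattice in $PU(n,1)$. It is torsion-free, so it is the fundamental group of a compact K\"ahler manifold. It is not solvable, so its series has a non-abelian factor. Let $\Pi_1$ be the largest term of the series whose quotient by the next smaller term is non-abelian. Then $\Pi_1$ contains a term $\Pi^{(j)}$ of the derived series, and it surjects onto the free metabelian group of rank two. Hence $\Pi/\Pi^{(j+2)}$ is solvable and not virtually nilpotent. By a theorem of Delzant \cite{Del}, a K\"ahler group with such a quotient virtually surjects onto the fundamental group of a closed surface of genus at least two. So $\Pi$ is large.
\end{proof}

To pass to $\cA_{H_3}$ we recall a classical uniformization. The mirrors of the icosahedral group define $15$ lines in $\PP^2$. They have $15$ double points, $10$ triple points and $6$ quintuple points, and each line carries two points of each kind. In particular the $15$ lines are the lines joining pairs of quintuple points. Let $S$ be the blow-up of $\PP^2$ at the triple and quintuple points, and let $D\subset S$ be the preimage of the union of the lines. Thus $D$ is a normal crossing divisor with $31$ smooth rational components. Give the weight $w=1$ to the six exceptional curves over the quintuple points, and the weight $w=5$ to the other $25$ components. Put $\zeta=e^{\pi i/5}$ and $\tau=(1+\sqrt5)/2$, and let $\BB^2$ be the complex hyperbolic plane.

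\begin{thm}[\cite{BHH}, \cite{CHL}]\label{unif}
There is a cocompact lattice $\Gamma_S\subset PU(2,1)$ with $\BB^2/\Gamma_S\cong S$. The quotient map $\BB^2\to S$ is unramified outside $D$. Near $D$ it has the local form $(z_1,z_2)\mapsto (z_1^{w_1},z_2^{w_2})$, where the exponents are the weights of the components. The lattice $\Gamma_S$ has finite index in the group generated by the complex reflections
$$v\mapsto v+(\zeta-1)\langle v,v_i\rangle v_i,\quad i=1,2,3,\qquad\text{where}\quad
(\langle v_i,v_j\rangle)=\begin{pmatrix}1&\tau^2&0\\ \tau^2&1&\tau\\ 0&\tau&1\end{pmatrix}.$$
\end{thm}

This is the icosahedral ball quotient of weight five in \cite{BHH}, and the case $H_3$, $p=10$, of \cite{CHL}. The off-diagonal entries of the matrix are $\cos(\pi/m)/\sin(\pi/10)$ for $m=5,3,2$. The reflection group is denoted by $\mathcal S(10,\sigma_{10})$ in \cite{DPP}.

\begin{proof}[Proof of Theorem \ref{mt}]
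The complement of the complexified mirrors in $\CC^3$ is homeomorphic to $\CC^*\times(S-D)$, and its fundamental group has finite index in $\cA_{H_3}$ (\cite{Br}). So it suffices to treat $\pi_1(S-D)$. Let $\widetilde D\subset\BB^2$ be the preimage of $D$. We have an exact sequence
\begin{equation}\label{ses}
1\to\pi_1(\BB^2-\widetilde D)\to\pi_1(S-D)\to\Gamma_S\to1 .
\end{equation}
Its kernel is normally generated by the elements $\mu_C^{w(C)}$, where $\mu_C$ is a meridian of the component $C$ of $D$.

First, $\Gamma_S$ is arithmetic. Indeed, the three reflections have matrices over $\ZZ[\zeta]$. The Galois conjugate of the Hermitian form, obtained by replacing $\tau$ with $-\tau^{-1}$, is positive definite, because $1-\tau^{-4}-\tau^{-2}>0$. So the unitary group of the form over $\ZZ[\zeta]$ gives an arithmetic lattice in $PU(2,1)$. It contains the lattice $\Gamma_S$, necessarily with finite index.

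Second, $\Gamma_S$ is large. Choose four quintuple points. No three of them are collinear. The pencil of conics through them defines a morphism $S\to\PP^1$ with irreducible general fiber. The three singular conics are pairs of lines of the arrangement, and they miss the other two quintuple points. The exceptional curves over the four base points are sections. So the three corresponding fibers consist of components of $D$ of weight $5$. We obtain a surjection
$$\pi_1(S-D)\to\pi_1(\PP^1-\{3\text{ points}\}).$$
It sends $\mu_C$ to a conjugate of a power of a loop around a puncture if $C$ lies in one of the three fibers, and to $1$ otherwise. Therefore $\Gamma_S$ surjects onto the $(5,5,5)$ triangle group. That group is a cocompact Fuchsian group, hence is large. By Theorem \ref{lattice}, $\Gamma_S$ has a normally poly-free subgroup $\Gamma_0$ of finite index.

Third, $\widetilde D$ is a union of complex lines, that is, of totally geodesic complex curves. This is contained in \cite{CHL}, and it can also be checked as follows. A smooth curve $C'$ in a smooth compact quotient of $\BB^2$ is totally geodesic if and only if its Euler characteristic is $2C'\cdot C'$ ([\cite{BHH}, Appendix B]). Apply this in the quotient by a torsion-free normal subgroup of finite index in $\Gamma_S$. For the curves over a component $C$ of $D$ the condition becomes
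$$2-\sum\Bigl(1-\frac1{w(C_1)}\Bigr)=\frac{2\,C\cdot C}{w(C)},$$
where the sum is over the other components $C_1$ which meet $C$. Both sides equal $-6/5$ for the strict transform of a line, $-2/5$ for the curve over a triple point, and $-2$ for the curve over a quintuple point.

The lines over one component of $D$ are pairwise disjoint, by the local form of the quotient map. When two lines of $\widetilde D$ meet, one of them is the mirror of a reflection of order $5$ which preserves the other. So they are orthogonal.

Finally, number the components of $D$, and let $\widetilde D_j$ be the preimage of the first $j$ of them. Put
$$K_j=\ker\bigl(\pi_1(\BB^2-\widetilde D)\to\pi_1(\BB^2-\widetilde D_j)\bigr),\qquad 0\leq j\leq31 .$$
These groups decrease from $K_0=\pi_1(\BB^2-\widetilde D)$ to $K_{31}=1$. They are normal in $\pi_1(S-D)$, since $\widetilde D_j$ is $\Gamma_S$-invariant. The quotient $K_{j-1}/K_j$ is the kernel of $\pi_1(\BB^2-\widetilde D_j)\to\pi_1(\BB^2-\widetilde D_{j-1})$, which is free by Proposition \ref{orth}. By \eqref{ses}, the preimage of $\Gamma_0$ in $\pi_1(S-D)$ is normally poly-free.
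\end{proof}

\begin{rem}{\rm
We do not settle Bestvina's question for $H_4$, $E_6$, $E_7$ or $E_8$. These Artin groups also surject onto complex hyperbolic lattices (\cite{CHL}). However, we do not know that those lattices are large, and their mirrors do not all meet orthogonally.}
\end{rem}

\section{A free normal subgroup}

This section contains the main step. Throughout, $X$ is a real or complex hyperbolic space of real dimension at least two, and $G$ is the identity component of its isometry group. We write $F$ for the free group of rank two and $T$ for its Cayley tree.

\begin{prop}\label{kernel}
Let $\Gamma\subset G$ be a large cocompact arithmetic lattice. Then there are a finite index subgroup $\Gamma_0\subset\Gamma$, an integer $k$, and a homomorphism $\Phi:\Gamma_0\to F^k$ whose kernel is free.
\end{prop}

\begin{rem}{\rm
The coordinates of $\Phi$ are conjugates of one free quotient by elements of the commensurator $\Comm(\Gamma)$. Arithmeticity is used only through the density of $\Comm(\Gamma)$ in $G$ ([\cite{Zim}, Section 6.2]). Translating one object by the commensurator is a familiar device. It is applied to cohomology classes in \cite{Ven} and to hypersurfaces in \cite{BHW}. Here it yields a function on $X$ which, at a fixed large scale, increases in one of any sufficiently many separated directions. The kernel is then shown to be free by examining the points where this function is almost maximal.}
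\end{rem}

We use the following two theorems.

\begin{thm}[Brooks, \cite{Bro}]\label{brooks}
On a normal covering of a closed Riemannian manifold with non-amenable deck group, the bottom of the $L^2$-spectrum of the Laplacian is positive.
\end{thm}

\begin{thm}[Almost Stability Theorem, \cite{DD}, III.8.5]\label{ast}
Let $E$ be a subset of a group $H$ such that the symmetric difference $E\triangle Es$ is finite for every $s\in H$. Let $H$ act by right translation on the set of those subsets of $H$ which have finite symmetric difference with $E$. Then this set is the vertex set of an $H$-tree with finite edge stabilizers.
\end{thm}

Scale the metric $d$ of $X$ so that the curvature is at most $-1$, and put $\overline X=X\cup\partial X$. Geodesic triangles in $\overline X$ are $1$-thin, and geodesics with a common ideal endpoint approach each other. For each $\theta>0$ there is a number $r(\theta)$ with the following property: if $y,z\in\overline X$ subtend an angle $\angle_x(y,z)\geq\theta$ at $x\in X$, then the geodesic from $y$ to $z$ passes within distance $r(\theta)$ of $x$.

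After passing to a finite index subgroup, we may assume that $\Gamma$ is torsion-free and that there is a surjection $\phi:\Gamma\to F$. Since $\Gamma\backslash X$ is a closed manifold, there is a $\phi$-equivariant map $f:X\to T$ which is $\lambda$-Lipschitz for some $\lambda$. For $g\in G$ put
$$d_g(x,y)=d_T(f(gx),f(gy)).$$
This pseudo-metric depends only on the coset $\Gamma g$. Its integral for the invariant probability measure on $\Gamma\backslash G$ is a $G$-invariant pseudo-metric. As $G$ is transitive on pairs of points at a given distance, there is a function $\psi$ with
$$\int_{\Gamma\backslash G}d_g(x,y)\,dg=\psi(d(x,y)).$$

\begin{lemma}\label{drift}
The limit $c=\lim_{t\to\infty}\psi(t)/t$ exists and is positive.
\end{lemma}

\begin{lemma}\label{hecke}
For every $R>0$ there are $g_1,\dots,g_k\in\Comm(\Gamma)$ such that
$$\Bigl|\frac1k\sum_{i=1}^k d_{g_i}(x,y)-\psi(d(x,y))\Bigr|\leq1\qquad\text{for all $x,y\in X$ with } d(x,y)\leq R .$$
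\end{lemma}

Fix an integer $m$ with $mc\geq2\lambda+2$, and put $\theta=\pi/(2m)$ and $r=r(\theta)$. Fix also a vertex $e$ of $T$. Given $g_1,\dots,g_k$, define a $\lambda$-Lipschitz function on $X$ by
$$h(x)=\frac1k\sum_{i=1}^k d_T(e,f(g_ix)).$$

\begin{lemma}\label{ascent}
There are $L>0$ and $g_1,\dots,g_k\in\Comm(\Gamma)$ with the following property. If $y_1,\dots,y_m$ lie at distance $L$ from a point $x$, and $\angle_x(y_j,y_l)\geq\theta$ for all $j\neq l$, then $h(y_j)\geq h(x)+\lambda+1$ for some $j$.
\end{lemma}

With $L$ and the $g_i$ fixed as in this lemma, put
$$\Gamma_0=\Gamma\cap\bigcap_{i=1}^k g_i^{-1}\Gamma g_i,\qquad
\Phi(\gamma)=\bigl(\phi(g_i\gamma g_i^{-1})\bigr)_{i=1}^k,\qquad N=\ker\Phi .$$
Then $\Gamma_0$ has finite index in $\Gamma$, and $h$ is $N$-invariant.

For $Z\subset\overline X$, let $J(Z)\subset X$ be the union of the geodesics joining two distinct points of $Z$. For a non-trivial subgroup $H\subset N$, let $\Lambda_H\subset\partial X$ be its limit set. It has at least two points, because the non-trivial elements of $\Gamma$ are loxodromic. Put
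$$J_H=J(\Lambda_H),\qquad\beta(H)=\sup_{J_H}h .$$

\begin{lemma}\label{gap}
Let $Z\subset\overline X$, and suppose that $h$ is bounded on $J(Z)$. Let $x\in J(Z)$ satisfy $h(x)>\sup_{J(Z)}h-1$, and suppose that no point of $Z$ is within distance $L$ of $x$. Then $Z$ is the disjoint union of two non-empty relatively closed sets $Z_1$ and $Z_2$, with $\angle_x(z_1,z_2)\geq\theta$ for all $z_1\in Z_1$ and $z_2\in Z_2$.
\end{lemma}

\begin{lemma}\label{locfree}
If $H\subset N$ is non-trivial and finitely generated, then $\beta(H)<\infty$ and $H$ is free.
\end{lemma}

\begin{lemma}\label{relative}
Let $1\neq H\subset H'\subset N$ be finitely generated subgroups, and suppose that $H$ lies in no proper free factor of $H'$. Then $\beta(H')\leq\beta(H)+\lambda(r+1)+1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{drift}]
The function $\psi$ is continuous and subadditive, so the limit exists.

The manifold $\widehat X=(\ker\phi)\backslash X$ is a normal covering of $\Gamma\backslash X$ with deck group $F$. By Theorem \ref{brooks}, the heat operator $P_s$ on $L^2(\widehat X)$ has norm $e^{-\nu s}$ for some $\nu>0$. Let $p_s(x,y)$ be the heat kernel of $X$, and let $Q\subset X$ be a bounded measurable fundamental domain for $\Gamma$. We regard $Q$ also as a subset of $\widehat X$. Consider the probability measure $\omega_s=p_s(x,y)\,dx\,dy/\vol Q$ on $Q\times X$.

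The map $f$ descends to $\widehat X$. Let $E_t\subset\widehat X$ be the set of points which it sends to within distance $t$ of $f(Q)$. This set is covered by the translates of $Q$ under the elements of $F$ of length at most $t+O(1)$. So $\vol E_t=O(3^t)$, and
$$\omega_s\{(x,y)\ |\ d_T(f(x),f(y))\leq t\}\leq\frac{\langle P_s1_{E_t},1_Q\rangle}{\vol Q}=O(3^{t/2}e^{-\nu s}).$$
For $t=\nu s$ the right side tends to zero as $s\to\infty$. Hence, for large $s$,
\begin{equation}\label{lower}
\int d_T(f(x),f(y))\,d\omega_s\geq\nu s/2 .
\end{equation}

Fix $o\in X$. The function $u(x)=\int_X d_T(f(x),f(y))p_s(x,y)\,dy$ is $\Gamma$-invariant, and the left side of \eqref{lower} is its mean value. As $p_s$ is $G$-invariant, this mean value is
$$\int_{\Gamma\backslash G}u(go)\,dg=\int_X\psi(d(o,y))\,p_s(o,y)\,dy .$$
The kernel $p_1$ has a finite first moment $C$. By the semigroup property, $\int d(o,y)p_s(o,y)\,dy\leq Cs$ for integers $s\geq 1$. If $c=0$, then for every $\eta>0$ we have $\psi(t)\leq\eta t+C_\eta$ for some constant $C_\eta$. The left side of \eqref{lower} is then at most $\eta Cs+C_\eta$, which contradicts \eqref{lower} when $\eta$ is small.
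\end{proof}

\begin{proof}[Proof of Lemma \ref{hecke}]
Call an {\it average} an operator on $C(\Gamma\backslash G)$ of the form
$$(Au)(g)=\frac1k\sum_{i=1}^k u(g_ig),$$
where $g_i\in\Comm(\Gamma)$, and the family of cosets $\Gamma g_i$, counted with multiplicity, is invariant under right multiplication by $\Gamma$. The last condition makes $Au$ a function on $\Gamma\backslash G$. Averages are closed under composition and under rational convex combinations. They fix the constants, do not increase the sup norm, and commute with right translations. They preserve the integral, since $u\mapsto\int Au$ is an invariant probability measure. Every $g\in\Comm(\Gamma)$ occurs in an average, because $\Gamma g\Gamma$ is a finite union of cosets. So every finite subset of $\Comm(\Gamma)$ occurs in an average.

\noindent
{\bf Claim.} If $u$ is real and continuous, then the constant $\int u$ is a uniform limit of functions $Au$.

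\noindent
{\it Proof of claim.} The functions $Au$ are uniformly bounded and equicontinuous. So their closure $\mathcal K$ is compact, and it is preserved by all averages. Choose $v\in\mathcal K$ with $\max v$ as small as possible. Suppose that $v$ is not constant. Then $U=\{g\in G\ |\ v(g)<\max v\}$ is open and non-empty. Since $\Comm(\Gamma)$ is dense, the sets $g^{-1}U$ with $g\in\Comm(\Gamma)$ cover $G$. Finitely many of them cover a compact set which surjects onto $\Gamma\backslash G$. If the corresponding elements occur in the average $A$, then $Av<\max v$ everywhere. This contradicts the choice of $v$. So $v$ is constant, and its value is $\int u$. The claim follows.

By composing averages, one average can be made to bring finitely many given functions close to their integrals. Let $\sigma$ be a unit speed geodesic, and put $u_t(g)=d_g(\sigma(0),\sigma(t))$. Then $\int u_t=\psi(t)$ and $\|u_t-u_{t'}\|\leq\lambda|t-t'|$. So there is an average $A$ with $\|Au_t-\psi(t)\|\leq1$ for all $t\in[0,R]$. A pair $(x,y)$ at distance $t$ has the form $(g\sigma(0),g\sigma(t))$, and then $(Au_t)(g)=\frac1k\sum d_{g_i}(x,y)$.
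\end{proof}

\begin{proof}[Proof of Lemma \ref{ascent}]
We start with an inequality in $T$. Let $a,b_1,\dots,b_m\in T$ satisfy $d_T(a,b_j)\leq\lambda L$. Write $(b|b')=\frac12(d_T(a,b)+d_T(a,b')-d_T(b,b'))$. Then
$$d_T(e,b_j)-d_T(e,a)=d_T(a,b_j)-2(e|b_j).$$
Choose $j_0$ so that $(e|b_{j_0})$ is largest. This number is at most $\lambda L$. For $j\neq j_0$ we have $(e|b_j)\leq(b_{j_0}|b_j)$, because $T$ is a tree. Therefore
\begin{equation}\label{tree}
\sum_j\bigl(d_T(e,b_j)-d_T(e,a)\bigr)\geq\sum_jd_T(a,b_j)-2\lambda L-\sum_{j<l}2(b_j|b_l).
\end{equation}

Put $\eta=1/(4m^2)$. By Lemma \ref{drift}, if $L$ is large then $|\psi(t)-ct|\leq\eta L-1$ for all $t\in[0,2L]$. Choose the $g_i$ by Lemma \ref{hecke} with $R=2L$, and put $\bar d=\frac1k\sum d_{g_i}$. Then $|\bar d-cd|\leq\eta L$ on pairs at distance at most $2L$.

Let $x,y_1,\dots,y_m$ be as in the statement. For $j\neq l$ we have $d(y_j,y_l)\geq2L-2r$, and so
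$$\bar d(x,y_j)+\bar d(x,y_l)-\bar d(y_j,y_l)\leq2cr+3\eta L .$$
Apply \eqref{tree} to $a=f(g_ix)$ and $b_j=f(g_iy_j)$, and take the mean over $i$. This gives
$$\sum_j\bigl(h(y_j)-h(x)\bigr)\geq m(c-\eta)L-2\lambda L-m^2(2cr+3\eta L)\geq L-2m^2cr .$$
The right side is at least $m(\lambda+1)$ if $L$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gap}]
The point $x$ lies in the interior of a geodesic joining two points $y,z\in Z$. The function $\alpha(w)=\angle_x(y,w)$ is continuous on $Z$, with $\alpha(y)=0$ and $\alpha(z)=\pi$. Moreover $\angle_x(w,w')\geq|\alpha(w)-\alpha(w')|$. Consider the open intervals
$$I_j=\bigl((2j-2)\theta,\,(2j-1)\theta\bigr)\subset(0,\pi),\qquad j=1,\dots,m .$$
If $\alpha(Z)$ misses some $I_j$, then the points with values below $I_j$ and those with values above $I_j$ form the required partition.

Otherwise choose $w_j\in Z$ with $\alpha(w_j)\in I_j$. Let $y_j$ be the point at distance $L$ from $x$ on the geodesic from $x$ to $w_j$. The points $y_j$ satisfy the hypothesis of Lemma \ref{ascent}. In the triangle with vertices $x,y,w_j$, the two sides through $y$ lie in $J(Z)$. So $y_j$ is within distance $1$ of $J(Z)$, and
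$$h(y_j)\leq\sup_{J(Z)}h+\lambda<h(x)+\lambda+1$$
for every $j$. This contradicts Lemma \ref{ascent}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{locfree}]
Let $Z\subset X$ be compact and connected. Then $J(Z)$ is bounded. By Lemma \ref{gap}, every $x\in J(Z)$ with $h(x)>\sup_{J(Z)}h-1$ lies within distance $L$ of $Z$. Hence
\begin{equation}\label{maxpr}
\sup_{J(Z)}h\leq\max_Zh+\lambda L+1 .
\end{equation}

Map a locally finite Cayley graph of $H$ equivariantly to $X$, sending edges to geodesic segments. This map is proper. The function $h$ is bounded on its image, since $h$ is $H$-invariant. Apply \eqref{maxpr} to the images of finite edge paths. It follows that $h$ is uniformly bounded on the segments joining images of vertices. Every geodesic in $J_H$ is a limit of such segments, so $\beta(H)<\infty$. Lemma \ref{gap}, applied to $Z=\Lambda_H$, now shows that $\Lambda_H$ is disconnected.

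Consequently $H$ is not one-ended. Indeed, suppose that it is. Remove the ball of radius $j$ from the Cayley graph, take the unique unbounded component, and let $C_j$ be the closure of its image in $\overline X$. The sets $C_j$ are compact, connected and nested, and their intersection is $\Lambda_H$. So $\Lambda_H$ would be connected.

Thus no finitely generated subgroup of the torsion-free group $N$ is one-ended. By Grushko's theorem, $H$ is a free product of finitely many finitely generated, freely indecomposable groups. By Stallings' theorem on ends \cite{St68}, each of them is infinite cyclic.
\end{proof}

\begin{proof}[Proof of Lemma \ref{relative}]
By Lemma \ref{locfree} we may choose $x\in J_{H'}$ with $h(x)>\beta(H')-1$. It suffices to show that $x$ is within distance $r+1$ of $gJ_H$ for some $g\in H'$, because $h\leq\beta(H)$ on $gJ_H$. Suppose that there is no such $g$.

Let $\Lambda_{H'}=Z_1\sqcup Z_2$ be the partition given by Lemma \ref{gap}. Every geodesic from $Z_1$ to $Z_2$ passes within distance $r$ of $x$. So each set $g\Lambda_H$, $g\in H'$, lies entirely in $Z_1$ or entirely in $Z_2$. Put
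$$E=\{g\in H'\ |\ g\Lambda_H\subset Z_1\}.$$
Then $EH=E$. The set $H'\Lambda_H$ is $H'$-invariant and has at least two points, so it is dense in $\Lambda_{H'}$. It therefore meets both $Z_1$ and $Z_2$. Hence $E$ and $H'-E$ are non-empty. Both are infinite, being unions of cosets of $H$.

Fix $\xi\in\Lambda_H$ and $s\in H'$. Suppose that exactly one of $g$ and $gs$ lies in $E$. Then $g\xi$ and $gs\xi$ lie in different parts. So $s\xi\neq\xi$, and $g^{-1}x$ is within distance $r$ of the geodesic $\ell$ from $\xi$ to $s\xi$. One end of $\ell$ is asymptotic to a geodesic in $J_H$, and the other to a geodesic in $sJ_H$. So there is a compact segment $\ell_0\subset\ell$, independent of $g$, such that $\ell-\ell_0$ lies within distance $1$ of $J_H\cup sJ_H$. By our assumption on $x$, the point $g^{-1}x$ must be within distance $r$ of $\ell_0$. This holds for only finitely many $g$. Thus $E\triangle Es^{-1}$ is finite.

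Theorem \ref{ast} gives an action of $H'$ on a tree. As $H'$ is torsion-free, the edge stabilizers are trivial, so the vertex stabilizers are free factors. The stabilizer of the vertex $E$ contains $H$. It is not all of $H'$, since $E$ is neither empty nor equal to $H'$. This contradicts the hypothesis on $H$.
\end{proof}

It remains to pass from local freeness to freeness.

\begin{proof}[Proof of Proposition \ref{kernel}]
We first note that each sublevel set of $h$ is contained in $NU$ for some open ball $U\subset X$. Indeed, let $Q$ be a compact set with $\Gamma_0Q=X$. The map $x\mapsto(f(g_ix))_i\in T^k$ is $\Phi$-equivariant, and $F^k$ acts properly on $T^k$. So the elements $\gamma\in\Gamma_0$ for which $\gamma Q$ meets a given sublevel set have finitely many images $\Phi(\gamma)$. That is, they lie in finitely many cosets of $N$.

Let $H\subset N$ be non-trivial and finitely generated. Choose an open ball $U$ which meets $J_H$ and satisfies
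$$\{x\in X\ |\ h(x)\leq\beta(H)+\lambda(r+2)+1\}\subset NU .$$
Let $N_1$ be the subgroup generated by the finitely many $\gamma\in N$ with $\gamma U\cap U\neq\emptyset$. Then $N_1U$ is a connected component of $NU$, and its stabilizer in $N$ is $N_1$.

Suppose that $H'\subset N$ is finitely generated, contains $H$, and has no proper free factor containing $H$. The $1$-neighborhood of $J_{H'}$ is $H'$-invariant and meets $U$. It is connected, since geodesics with a common endpoint approach each other. By Lemma \ref{relative} it lies in $NU$, hence in $N_1U$. It follows that
\begin{equation}\label{bounded}
H'\subset N_1 .
\end{equation}
In particular $H\subset N_1$.

All finitely generated subgroups of $N$ are free, by Lemma \ref{locfree}. Recall from Kurosh's theorem that a free factor meets any subgroup in a free factor of that subgroup. In particular there is a smallest free factor $\overline H$ of $N_1$ containing $H$. Let $N_2\subset N$ be finitely generated with $N_1\subset N_2$, and let $H'$ be the smallest free factor of $N_2$ containing $H$. By \eqref{bounded}, $H'\subset N_1$. So $H'$ is a free factor of $N_1$, and it contains $\overline H$ as a free factor. By minimality $H'=\overline H$. Thus $\overline H$ is a free factor of every such $N_2$. By Kurosh's theorem again, it is a free factor of every finitely generated subgroup of $N$ which contains it.

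We may assume that $N\neq1$. List its non-trivial elements as $\gamma_1,\gamma_2,\dots$, and put $H_1=\overline{\langle\gamma_1\rangle}$ and $H_{j+1}=\overline{\langle H_j,\gamma_{j+1}\rangle}$. Each $H_j$ is a free factor of the free group $H_{j+1}$. So a basis of $H_j$ extends to a basis of $H_{j+1}$, and the union of these bases is a basis of $N$. Hence $N$ is free.
\end{proof}

\section{An orthogonal arrangement}

Here we prove the second ingredient of Theorem \ref{mt}. For a family $\cH$ of complex lines in $\BB^2$, write $M(\cH)$ for the complement of their union.

\begin{prop}\label{orth}
Let $\cH$ be a locally finite family of complex lines in $\BB^2$ which is invariant under a cocompact lattice. Suppose that any two of its lines are disjoint or orthogonal. Let $\cH'\subset\cH$ be such that the lines of $\cH-\cH'$ are pairwise disjoint. Then the kernel $K$ of $\pi_1(M(\cH))\to\pi_1(M(\cH'))$ is free.
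\end{prop}

When $\cH'$ is empty this is a well-known application of Morse theory; see \cite{ACT} for a study of such arrangements. The general case uses the following two theorems.

\begin{thm}[Allcock, \cite{All}]\label{allcock}
Let $\cH'$ be a locally finite family of complex lines in $\BB^2$, any two of which are disjoint or orthogonal. Then the universal cover of $M(\cH')$ is contractible, and its metric completion is a CAT$(0)$ space.
\end{thm}

\begin{thm}[Stallings, \cite{St65}]\label{stallings}
A homomorphism of groups which is bijective on $H_1(-;\ZZ)$ and surjective on $H_2(-;\ZZ)$ induces isomorphisms between the quotients by corresponding terms of the lower central series.
\end{thm}

Let $Y$ be the universal cover of $M(\cH')$, and let $\widehat Y$ be its completion. A {\it sheet} is a component of the preimage in $Y$ of a line of $\cH-\cH'$. The sheets are pairwise disjoint. Let $W\subset Y$ be the complement of their union, so that $K=\pi_1(W)$. For $U\subset\widehat Y$ put $U^\circ=U\cap W$.

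Call an open ball in $\BB^2$ {\it standard} if every line of $\cH$ which meets it passes through its center. At most two lines meet a standard ball, and the fundamental group of their complement in the ball is free abelian on their meridians. By cocompactness there is $\epsilon>0$ such that every ball of radius $4\epsilon$ lies in a standard ball. For a sheet $\Sigma$, let $T_\Sigma$ be its open $4\epsilon$-neighborhood in $\widehat Y$.

\begin{lemma}\label{local}
{\rm (a)} If $U\subset\widehat Y$ is non-empty, open and convex, then $U^\circ$ is non-empty and connected.

{\rm (b)} Every sheet $\Sigma$ is simply connected, $T_\Sigma$ is convex, and $\pi_1(T_\Sigma^\circ)$ is generated by a meridian of $\Sigma$.

{\rm (c)} Let $V\subset\widehat Y$ be an open ball of radius $2\epsilon$ centered in $W$. Then either $V\subset T_\Sigma$ for some sheet $\Sigma$, or $\pi_1(V^\circ)\to K$ is trivial.
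\end{lemma}

\begin{lemma}\label{generate}
One can choose a based meridian $\mu_\Sigma$ for each sheet $\Sigma$ so that the elements $\mu_\Sigma$ generate $K$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
(a) The space $Y$ is a length space and is dense in $\widehat Y$. So every open ball of $\widehat Y$ meets $Y$ in a non-empty connected set: two of its points can be joined by almost shortest paths to a point of $Y$ very close to the center. As $U$ is open and connected, $U\cap Y$ is therefore non-empty and connected. Removing a closed submanifold of real codimension two preserves both properties.

(b) Suppose that $\Sigma$ lies over the line $\ell$. The nearest point projection $\rho:\BB^2\to\ell$ is $1$-Lipschitz, and its fibers are the complex lines orthogonal to $\ell$. Every line of $\cH'$ which meets $\ell$ is such a fiber. So $\rho$ retracts $M(\cH')$ onto $\ell\cap M(\cH')$. Hence the inclusion of $\ell\cap M(\cH')$ is injective on fundamental groups, and $\Sigma$ is simply connected.

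The map $\rho$ lifts to a $1$-Lipschitz retraction of $Y$ onto $\Sigma$. This extends to a $1$-Lipschitz retraction of $\widehat Y$ onto the closure of $\Sigma$. Geodesics in a CAT$(0)$ space are unique, so this closure is convex, and so is its neighborhood $T_\Sigma$.

By the choice of $\epsilon$, the open $4\epsilon$-neighborhood of $\ell$ meets no lines of $\cH$ other than $\ell$ and fibers of $\rho$. So its intersection with $M(\cH')$ is a disc bundle over $\ell\cap M(\cH')$. The set $T_\Sigma\cap Y$ is the component of the preimage of this bundle which contains $\Sigma$. Thus $T_\Sigma^\circ$ is a bundle of punctured discs over $\Sigma$, and its fundamental group is generated by a meridian.

(c) If $V$ meets a sheet $\Sigma$, then $V\subset T_\Sigma$. Suppose that it meets none. The set $V\cap Y$ projects onto $V_0\cap M(\cH')$, where $V_0\subset\BB^2$ is a ball of radius $2\epsilon$. So $V_0$ meets no line of $\cH-\cH'$. A loop in $V^\circ$ projects to a loop in $V_0$, which has linking number zero with those lines. It also has linking number zero with each line of $\cH'$, because it is null-homotopic in $M(\cH')$. Since it lies in a standard ball, it is null-homotopic in $M(\cH)$.
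\end{proof}

\begin{proof}[Proof of Lemma \ref{generate}]
Fix a base point $o\in W$. Let $U_n\subset\widehat Y$ be the open ball of radius $n\epsilon$ about $o$. After decreasing $\epsilon$, we may assume that $U_1\subset W$. For each sheet $\Sigma$, take the least $n\geq1$ such that $U_n$ meets $T_\Sigma$. Let $\mu_\Sigma$ be a loop which runs inside $U_n^\circ$ from $o$ to a point $y_\Sigma\in T_\Sigma^\circ$, then around a meridian in $T_\Sigma^\circ$, and then back along the same path.

Let $W'\to W$ be the connected based covering which corresponds to the subgroup generated by all the $\mu_\Sigma$. It suffices to show that this covering has a section. We construct compatible based sections $\sigma_n$ over the sets $U_n^\circ$. The section $\sigma_1$ exists because $U_1$ is contractible. Suppose that $\sigma_n$ has been constructed.

Let $\Sigma$ be a sheet such that $T_\Sigma$ meets $U_n$. Since $\mu_\Sigma$ lifts to a loop, the generator of $\pi_1(T_\Sigma^\circ,y_\Sigma)$ lifts to a loop at $\sigma_n(y_\Sigma)$. So there is a section over $T_\Sigma^\circ$ which agrees with $\sigma_n$ at $y_\Sigma$. It agrees with $\sigma_n$ on all of $(T_\Sigma\cap U_n)^\circ$, because this set is connected by Lemma \ref{local}(a) and (b).

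Now let $y\in U_{n+1}^\circ$, and let $V_y$ be the open ball of radius $2\epsilon$ about $y$. It meets $U_n$. There is a unique section $\sigma_y$ over $V_y^\circ$ which agrees with $\sigma_n$ on the non-empty connected set $(V_y\cap U_n)^\circ$. In the first case of Lemma \ref{local}(c) this follows from the previous paragraph. In the second case it holds because the covering is trivial over $V_y^\circ$.

If $y'$ is close to $y$, then $V_y\cap V_{y'}$ meets $U_n$. So $\sigma_y$ and $\sigma_{y'}$ agree on the connected set $(V_y\cap V_{y'})^\circ$. Therefore $\sigma_{n+1}(y)=\sigma_y(y)$ defines a continuous section over $U_{n+1}^\circ$, and it extends $\sigma_n$. The sets $U_n^\circ$ exhaust $W$, so the covering has a global section.
\end{proof}

\begin{proof}[Proof of Proposition \ref{orth}]
The manifold $Y$ is contractible by Theorem \ref{allcock}. The sheets form a closed complex submanifold of complex codimension one. The exact sequence of the pair and the Thom isomorphism give
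$$H_j(W)\cong H_{j+1}(Y,W)\cong\bigoplus_\Sigma H_{j-1}(\Sigma),\qquad j\geq1 .$$
So the classes of the $\mu_\Sigma$ form a basis of $H_1(W)=H_1(K)$. By Lemma \ref{local}(b) we have $H_2(W)=0$, and hence $H_2(K)=0$.

Let $F'$ be the free group on the set of sheets. Consider the homomorphism $F'\to K$ which sends $\Sigma$ to $\mu_\Sigma$. It is surjective by Lemma \ref{generate}. By Theorem \ref{stallings}, its kernel lies in every term of the lower central series of $F'$. Free groups are residually nilpotent, so the kernel is trivial. Thus $K\cong F'$ is free.
\end{proof}

\end{document}
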